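\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\emp}{emp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Gen}{Gen}
\theoremstyle{definition}\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{The dimension of every projection of a $(\times m_1,\dots,\times m_d)$-invariant measure}
\author{Claude}
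\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For multiplicatively independent $m$ and $n$, the non-principal projections of a $(\times m,\times n)$-invariant measure are known to have the expected dimension when the measure is a product (Hochman and Shmerkin), a Bernoulli measure (Ferguson, Fraser and Sahlsten) or a Gibbs measure (Almarza). We prove this for every invariant measure. More generally, let $m_1,\dots,m_d$ be pairwise multiplicatively independent. We show that every linear image of every ergodic $(\times m_1,\dots,\times m_d)$-invariant measure is exact dimensional, and we compute its dimension. The answer is the value of a linear program whose data are the entropies of the coordinate marginals and the ranks of the sets of columns of the linear map. The proof bounds the number of typical points in every fibre, by an entropy argument and an induction on the number of rows.
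\end{abstract}

\section{Introduction}

A principle going back to Furstenberg \cite{Fur} holds that expansions in multiplicatively independent bases share no structure. For measures invariant under $T_{m,n}(x,y)=(mx,ny)\bmod 1$, it suggests that the two coordinate projections $\pi_1,\pi_2$ are the only possible exceptions in Marstrand's projection theorem. This has been confirmed in the following cases, where $\dim_*$ denotes lower Hausdorff dimension.

\begin{theorem}[\cite{HS,FFS,Alm}]\label{known}
Let $\log m/\log n$ be irrational. Let $\mu$ be either the product of a $\times m$-invariant and a $\times n$-invariant measure, or the $T_{m,n}$-invariant image of a Gibbs measure for a H\"older potential on a transitive subshift of finite type. Then $\dim_*\pi\mu=\min\{1,\dim_*\mu\}$ for every orthogonal projection $\pi\neq\pi_1,\pi_2$ onto a line.
\end{theorem}

The product case is due to Hochman and Shmerkin \cite{HS}. Ferguson, Fraser and Sahlsten \cite{FFS} treated Bernoulli measures and raised the problem of general invariant measures and sets, and Almarza \cite{Alm} treated Gibbs measures. The analogue for Bedford--McMullen carpets is in \cite{FJS}. Py\"or\"al\"a \cite{Py} extended the Bernoulli case in another direction, to planar diagonal self-affine measures with overlaps. In higher dimensions, Corso and Shmerkin \cite{CS} obtained the sharp bound for slices of \emph{products} of invariant sets by subspaces in general position.

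In this paper we remove the restrictions on the measure, on the ambient dimension and on the projection. Fix integers $m_1,\dots,m_d\ge2$, put $\lambda_i=\log m_i$, and assume throughout that
\[
\lambda_i/\lambda_j\notin\mathbb{Q}\qquad(i\ne j).
\]
Let $T(x)=(m_1x_1,\dots,m_dx_d)\bmod1$ on $\TT^d$, which we identify with $[0,1)^d$. For a $T$-invariant probability measure $\mu$ and $S\subseteq[d]=\{1,\dots,d\}$, let $h_\mu(S)$ be the entropy of the factor formed by the coordinates in $S$. For a matrix $L$, let $\rk_L(S)$ be the rank of the columns indexed by $S$. Define
\begin{equation}\label{LP}
V(\mu,L)=\max\Big\{\sum_{i=1}^dz_i:\ z_i\ge0,\ \ \sum_{i\in S}\lambda_iz_i\le h_\mu(S),\ \ \sum_{i\in S}z_i\le\rk_L(S)\ \text{ for all }S\Big\}.
\end{equation}

\begin{theorem}\label{main}
Let $L:\RR^d\to\RR^k$ be any linear map. If $\mu$ is $T$-invariant and ergodic, then $L\mu$ is exact dimensional and
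\[
\dim L\mu=V(\mu,L).
\]
If $\mu$ is only invariant, with ergodic components $\mu_x$, then for $\mu$-a.e.\ $x$ the local dimension of $L\mu$ at $Lx$ exists and equals $V(\mu_x,L)$.
\end{theorem}

For $L$ the identity this is the dimension formula of Kenyon and Peres \cite{KP}. Pairwise independence cannot be dropped (Section \ref{concl}). Exact dimensionality is also a real part of the statement, since it can fail for projections of ergodic measures on other self-affine sets \cite{FX,MS}.

We say that $L$ is in \emph{general position} if $k\le d$ and any $k$ of its columns are linearly independent.

\begin{corollary}\label{general}
If $L:\RR^d\to\RR^k$ is in general position, then
\[
\dim_*L\mu=\min\{k,\dim_*\mu\}\qquad\text{and}\qquad\dim_HL(A)=\min\{k,\dim_HA\}
\]
for every $T$-invariant measure $\mu$ and every nonempty closed set $A\subseteq\TT^d$ with $TA\subseteq A$. In particular, the conclusion of Theorem \ref{known} holds for all $T_{m,n}$-invariant measures.
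\end{corollary}

As far as we know, this is new already for $d=2$. Outside general position the answer can be less obvious.

\begin{example}
Take the bases $2,3,5$. Let $x_1$ be uniform, let $x_2$ be independent of $x_1$ and have the middle-third Cantor distribution, and let the base $5$ digits of $x_3$ be the binary digits of $x_1$. For $Lx=(x_1+x_2,x_3)$, formula (\ref{LP}) gives $\dim L\mu=1+\frac{\log2}{\log3}\cdot\frac{\log2}{\log5}$. This is smaller than $\dim\mu$, and smaller than the sum of the dimensions of the two coordinates of $Lx$.
\end{example}

The lower bound in Theorem \ref{main} comes from an estimate that holds for \emph{every} fibre of $L$. Let $\Gen(\mu)$ be the set of points in whose expansion all blocks of digits occur with the frequencies prescribed by $\mu$, and let $\dim_P$ denote packing dimension.

\begin{theorem}\label{fibres}
Let $\mu$ be ergodic and let $L$ be linear. For every $y\in\RR^k$,
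\[
\dim_P\big(\Gen(\mu)\cap L^{-1}(y)\big)\le\dim\mu-V(\mu,L).
\]
Moreover, there are sets $G$ of measure arbitrarily close to $1$ such that, for every $\eps>0$, we have $\mu(G\cap L^{-1}B(y,\rho))=O(\rho^{V(\mu,L)-\eps})$ as $\rho\to0$, uniformly in $y$.
\end{theorem}

The proofs in \cite{FFS,Alm} show that $\mu$ generates a CP-chain, and this is where independence or the Gibbs property is needed. We do not study the scenery of $\mu$. Instead we magnify a largest fibre and pass to a stationary limit, as in Furstenberg's work on slices \cite{Fur}. In the limit the slope of the fibre is a factor of zero entropy, so it is nearly independent of the digits, while two points of a fibre can reveal it. These two ideas come from the proofs of the slicing conjecture by Wu \cite{Wu19} and Austin \cite{Aus}. They rely there on Marstrand's slicing theorem, which is not available for our restricted families of slopes when $d\ge3$.

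Our substitute is to differentiate with respect to the slope. Either the derivative is nearly constant on a fibre, or a map with one row fewer has a fibre that is too large. This alternative is akin to saturation along a line in \cite{Ho,CS}, and small perturbations of the direction are also used in \cite{Wu25}, but we need no inverse theorem. A second ingredient handles maps that are not in general position. It consists in reading the coordinates at unequal speeds, chosen by solving the dual of (\ref{LP}).

The paper is organized as follows. Section \ref{prelim} fixes notation and gives the dual formula. Section \ref{symbolic} states a symbolic counting theorem and translates it into an estimate for the fibres of $L$. Section \ref{process} constructs the stationary process, and Section \ref{proof} proves the counting theorem and the results above.

\section{Entropy and dimension}\label{prelim}

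\subsection{Preliminaries}

Logarithms are natural. We write $H$ and $I$ for Shannon entropy and mutual information, and $H(\,\cdot\mid\cdot\,;E)$ for entropy computed after conditioning on the event $E$. For a vector $z$, let $[z]_r$ be the cell containing $z$ in the standard grid of mesh $e^{-r}$.

We say that $U$ \emph{determines} $U'$ if each value of $U$ is compatible with $O(1)$ values of $U'$, with a bound independent of the scale parameters. Then $H(U'\mid U)=O(1)$. For instance, if $U$ locates $z$ to within $O(e^{-r})$, then $U$ determines $[z]_r$.

The lower and upper local dimensions of a measure $\nu$ on $\RR^k$ at $y$ are the lower and upper limits of $\log\nu(B(y,\rho))/\log\rho$ as $\rho\to0$. The essential infimum of the former is $\dim_*\nu$. The measure is exact dimensional if both equal one constant almost everywhere. We use the mass distribution principle and two other standard facts (see \cite[Chapters 2 and 10]{Fal}).
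\begin{itemize}
\item[(D1)] The set where the lower local dimension of $\nu$ is less than $v$ has Hausdorff dimension at most $v$.
\item[(D2)] On a set of upper box dimension at most $v$, the upper local dimension of $\nu$ is at most $v$ almost everywhere.
\end{itemize}

\subsection{The dual formula}

Fix an invariant $\mu$ and a linear map $L$, and write $h=h_\mu$, $\rk=\rk_L$ and $\one=(1,\dots,1)$. Inequalities between vectors, and the operations $\vee$ and $\wedge$, are coordinatewise. For $r\in[0,\infty)^d$ put
\[
F(r)=F_\mu(r)=\int_0^\infty h(\{i:r_i/\lambda_i>p\})\,dp,\qquad
R(r)=\int_0^\infty\big(\rk([d])-\rk(\{i:r_i\le s\})\big)\,ds,
\]
and $\Phi=F-R$.

\begin{lemma}\label{dual}
The function $\Phi$ is Lipschitz, positively homogeneous and convex, and it satisfies $\Phi(r\vee r')+\Phi(r\wedge r')\le\Phi(r)+\Phi(r')$. Moreover,
\begin{equation}\label{dualeq}
V(\mu,L)=R(\one)+\min_{r\in[0,1]^d}\Phi(r).
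\end{equation}
We have $V(\mu,\mathrm{Id})=F(\one)$, and $V(\mu,L)=\min\{k,F(\one)\}$ if $L$ is in general position.
\end{lemma}

\begin{proof}
The set functions $h$ and $\rk$ are monotone and submodular, and vanish on $\emptyset$. The Lipschitz property, homogeneity and the displayed lattice inequality follow from the definitions.

For such a set function $f$, let $\Pi(f)=\{z\ge0:\sum_{i\in S}z_i\le f(S)\text{ for all }S\}$. Edmonds' greedy theorem \cite{Ed} states that $\max_{z\in\Pi(f)}a\cdot z=\int_0^\infty f(\{i:a_i>s\})\,ds$ for $a\ge0$. Hence, for $r\in[0,1]^d$,
\[
R(\one)+\Phi(r)=F(r)+\int_0^1\rk(\{i:r_i\le s\})\,ds=\max_{p\in\Pi(h),\,w\in\Pi(\rk)}\sum_i\Big(\frac{p_i}{\lambda_i}r_i+w_i(1-r_i)\Big).
\]
This gives convexity. By the minimax theorem, the minimum over $r$ equals $\max_{p,w}\sum_i\min\{p_i/\lambda_i,w_i\}$. This is $V(\mu,L)$, because the sets $\Pi(f)$ are closed under decreasing coordinates.

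Finally, $h(\{i\})\le\lambda_i$, so the entropy constraints in (\ref{LP}) already imply $z_i\le1$. The rank constraints are therefore redundant for the identity, and reduce to $\sum_iz_i\le k$ in general position.
\end{proof}

\section{The symbolic setting}\label{symbolic}

\subsection{Encoding and typical words}

Let $\Sigma=\prod_i\{0,\dots,m_i-1\}$. For a finite or infinite sequence $\omega$ over $\Sigma$, let $x(\omega)\in[0,1]^d$ be the point with these digits. By choosing expansions that do not end in a string of digits $m_i-1$, we turn a $T$-invariant measure into a shift-invariant measure with the same entropies $h(S)$. From now on $\mu$ is any shift-invariant measure on $\Sigma^\NN$, and $L\mu$ is its image under $\omega\mapsto Lx(\omega)$.

For a word $w$ over a finite alphabet, let $\emp(w)$ be the invariant measure on the orbit of $www\cdots$. Fix a metric for the weak topology. We call $w$ \emph{$\delta$-typical for $\nu$} if $\emp(w)$ is at distance less than $\delta$ from $\nu$. A sequence $\omega$ is \emph{generic} for $\nu$ if $\emp(\omega_1\dots\omega_n)\to\nu$.

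\begin{lemma}\label{typical}
Let $\nu$ be a shift-invariant measure over a finite alphabet.
\begin{itemize}
\item[(a)] Let $\pi$ be a map to another alphabet, applied letter by letter, and let $\eps>0$. If $\delta$ is small and $n$ is large, then at most $\exp(n(h(\nu)-h(\pi\nu)+\eps))$ $\delta$-typical words of length $n$ have any given image under $\pi$.
\item[(b)] Let $\nu$ be ergodic and $a,\delta>0$. If $\delta'$ is small and $n$ is large, then every subword of length at least $an$ of a $\delta'$-typical word of length $n$ is $\delta$-typical.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $H_q(\nu)$ be the entropy of a $q$-block conditioned on its image under $\pi$. Choose $q$ with $H_q(\nu)/q<h(\nu)-h(\pi\nu)+\eps/2$. Let $w$ be uniform on the set to be counted, and let $\nu'$ be the expectation of $\emp(w)$. Cut $w$ into $q$-blocks in each of the $q$ possible ways. Subadditivity and concavity of conditional entropy give $H(w)\le(n/q)H_q(\nu')+O(q)$, and $H_q(\nu')$ is close to $H_q(\nu)$ when $\delta$ is small.

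(b) Otherwise, passing to a limit gives $\nu=a'\nu_1+(1-a')\nu_2$ with $a'\ge a$, with $\nu_1,\nu_2$ invariant and $\nu_1\ne\nu$. This contradicts ergodicity.
\end{proof}

\subsection{Words read at different speeds}

When we magnify a point, its coordinates are read at different positions of $\omega$. At each position, some coordinates are being read and some others are known already. The following definition describes this situation.

\begin{definition}
A \emph{scheme} is a nonempty finite set $\cK$ of \emph{sources}. Each source $K$ has
\begin{itemize}
\item a speed $\ell_K>0$ and a nonempty set of coordinates $J_K\subseteq[d]$, the sets $J_K$ being disjoint;
\item an alphabet $\Lambda_K\times\prod_{i\in J_K}\{0,\dots,m_i-1\}$, where $\Lambda_K$ is a finite set of \emph{labels};
\item an ergodic shift-invariant measure $\nu_K$ over this alphabet.
\end{itemize}
\end{definition}

Write $\ell=(\ell_K)$ and $J=\bigcup_K J_K$. For $i\in J_K$ put $K(i)=K$ and $b_i=\ell_K\lambda_i$. Let $\beta_1>\dots>\beta_{c_0}$ be the values of the $b_i$, and let $C_c=\{i:b_i=\beta_c\}$. A \emph{block map} is a tuple $M=(M_c)_{c\le c_0}$, where $M_c$ is a real matrix with $k_c\ge0$ rows and with columns indexed by $C_c$.

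A \emph{configuration} $X$ of length $t$ consists of one word of length $\lfloor\ell_Kt\rfloor$ for each source. It is $\delta$-typical if each word is $\delta$-typical for the corresponding $\nu_K$. Its digits define a point $x(X)\in[0,1]^J$. A superscript $c$ denotes the restriction of a vector to $C_c$. For a \emph{phase} $\theta\in\RR^\cK$, let $\Delta_\theta$ be the diagonal matrix with entries $m_i^{\theta_{K(i)}}$, $i\in J$; we use the same symbol for its restriction to each $C_c$. The \emph{output} of $X$ is
\[
Y(X;M,\theta)=\Big(\text{all labels of }X,\ \big([M_c\Delta_\theta\,x(X)^c]_{\beta_ct}\big)_{c\le c_0}\Big).
\]

For $s<t$, let $X_s$ be the initial configuration of length $s$, and let $X_{s,t}$ be the configuration of length $t-s$ that follows it. At most one letter of each source is left over. Writing $\{\cdot\}$ for fractional parts, we have, for bounded $\theta$,
\begin{equation}\label{magnify}
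\Delta_\theta\,x(X)^c=\Delta_\theta\,x(X_s)^c+e^{-\beta_cs}\Delta_{\theta+\{s\ell\}}\,x(X_{s,t})^c+O(e^{-\beta_ct}).
\end{equation}

Let $\mathcal N_t(M,\theta,\delta)$ be the largest number of $\delta$-typical configurations of length $t$ that have the same output, and set
\[
\gamma(M)=\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\max_{\theta\in[0,1]^\cK}\mathcal N_t(M,\theta,\delta).
\]
For $S\subseteq J$, let $\nu_K^S$ be obtained from $\nu_K$ by erasing the digits of the coordinates in $S$. Put
\[
g(S)=\sum_K\ell_K\big(h(\nu_K)-h(\nu_K^S)\big),\qquad
\Gamma(M)=\max_{S\subseteq J}\Big(g(S)-\sum_c\beta_c\rk_{M_c}(S\cap C_c)\Big).
\]
The following counting theorem is proved in Sections \ref{process} and \ref{proof}.

\begin{theorem}\label{local}
For every scheme and every block map, $\gamma(M)\le\Gamma(M)$.
\end{theorem}

\subsection{From the symbolic to the geometric estimate}

Given a scale $N$ and $r\in[0,1]^d$, the \emph{truncation} $\omega|_r$ records the first $\lfloor Nr_i/\lambda_i\rfloor$ digits of each coordinate $i$. It confines $x(\omega)$ to a box with sides $O(e^{-Nr_i})$. Put $n=\lfloor N/\min_i\lambda_i\rfloor$.

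\begin{theorem}\label{global}
Let $\mu$ be ergodic, let $L$ be linear, and put $V=V(\mu,L)$. For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $N$ and all $y\in\RR^k$. If $\mathcal W$ is the set of $\delta$-typical words $w\in\Sigma^n$ with $|Lx(w)-y|\le e^{-N}$, then
\[
\#\{w|_\one:w\in\mathcal W\}\le e^{N(F(\one)-V+\eps)},\qquad\#\mathcal W\le e^{nh([d])-N(V-\eps)}.
\]
\end{theorem}

\begin{proof}[Proof, assuming Theorem \ref{local}]
We reveal $w|_r$ as $r$ increases from $0$ to $\one$. For $r\le r'$ define
\[
\cost(r,r')=\Phi(r')-\min_{r\le r''\le r'}\Phi(r'')\ge0.
\]

\emph{One step.} Let $0\le r\le r+b\le\one$ with $b\neq0$. Call $[r_i,r_i+b_i]$ the \emph{scale interval} of $i$, and $[r_i/\lambda_i,(r_i+b_i)/\lambda_i]$ its \emph{position interval}. The step from $r$ to $r+b$ is \emph{good} if any two intervals of the same kind either coincide, or one lies to the left of the other (a common endpoint is allowed). We claim that, for a good step and $\eps'>0$, if $\delta$ is small and $N$ is large, then
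\begin{equation}\label{step}
\text{given $w|_r$, there are at most $e^{N(\cost(r,r+b)+\eps')}$ values of $w|_{r+b}$ with $w\in\mathcal W$.}
\end{equation}

Take one source $K$ for each nondegenerate position interval. Its speed is the length of the interval, and $J_K$ consists of the coordinates having that interval. Its labels are the digits of the set $J_K^+$ of coordinates whose position intervals lie to the right. Let $\nu_K$ be the marginal of $\mu$ on $J_K\cup J_K^+$. The numbers $b_i$ of this scheme are the given ones.

The letters of $w$ in these intervals, dilated by $N$, form a configuration $X$ of length $N$, up to one extra letter per source. By Lemma \ref{typical}(b), $X$ is as typical as we wish when $\delta$ is small. Its labels are part of $w|_r$, and $(w|_r,X)$ determines $w|_{r+b}$. Put $\theta_{K(i)}=\{Nr_i/\lambda_i\}$.

Let $U$ be the set of all coordinates having a given nondegenerate scale interval $[r_U,r_U+b_U]$. Let $U^-$ be the set of coordinates whose scale intervals lie to the left of it. Write $v_i$ for the columns of $L$, and $P_U$ for the orthogonal projection with kernel $\operatorname{span}\{v_j:j\in U^-\}$. In $P_ULx(w)$ the coordinates in $U^-$ disappear. Those outside $U\cup U^-$ are located by $w|_r$ to within $O(e^{-N(r_U+b_U)})$. Since $|Lx(w)-y|\le e^{-N}$, it follows that $w|_r$ locates
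\[
\sum_{i\in U}m_i^{\theta_{K(i)}}x(X)_i\,P_Uv_i
\]
to within $O(e^{-Nb_U})$. Let $M_c$ be the direct sum of the matrices $(P_Uv_i)_{i\in U}$ over all $U$ with $b_U=\beta_c$. We have shown that $w|_r$ determines $Y(X;M,\theta)$.

For $S\subseteq J$, let $b^S$ be $b$ with its coordinates in $S$ replaced by $0$. The definitions of $F$ and $R$ give
\begin{align*}
g(S)&=\sum_K\ell_K\big(h(J_K\cup J_K^+)-h((J_K\setminus S)\cup J_K^+)\big)=F(r+b)-F(r+b^S),\\
\sum_c\beta_c\rk_{M_c}(S\cap C_c)&=\sum_Ub_U\big(\rk(U^-\cup(U\cap S))-\rk(U^-)\big)=R(r+b)-R(r+b^S).
\end{align*}
Thus $\Gamma(M)=\max_S\big(\Phi(r+b)-\Phi(r+b^S)\big)\le\cost(r,r+b)$, and Theorem \ref{local} yields (\ref{step}).

\emph{The path.} Fix a small $\eta>0$, let $\rho$ minimize $\Phi$ on $[\eta,1]^d$, and put
\[
r(\tau)=(\tau\rho)\wedge\one,\qquad0\le\tau\le1/\eta.
\]
This is a piecewise linear increasing path from $0$ to $\one$.

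Suppose $\tau<\tau'\le1$. Every point between $r(\tau)$ and $r(\tau')$ is within $\eta(\tau'-\tau)$, in the supremum norm, of the cube $[\eta\tau',\tau']^d$. On this cube $\Phi\ge\tau'\Phi(\rho)=\Phi(r(\tau'))$. Hence $\cost(r(\tau),r(\tau'))\le C\eta(\tau'-\tau)$, where $C$ is the Lipschitz constant of $\Phi$.

Suppose instead that $\tau\ge1$ and $r(\tau)\le r'\le\one$. Then $r'\wedge\tau\rho=r(\tau)$ and $r'\vee\tau\rho\in\tau[\eta,1]^d$. By Lemma \ref{dual},
\[
\Phi(r')-\Phi(r(\tau))\ge\Phi(r'\vee\tau\rho)-\Phi(\tau\rho)\ge0.
\]
So $\cost(r(\tau),r(\tau'))=\Phi(r(\tau'))-\Phi(r(\tau))$ for $1\le\tau<\tau'$. By (\ref{dualeq}), the total cost of any subdivision of the path that includes $\tau=1$ is therefore at most
\[
C\eta+\Phi(\one)-\Phi(\rho)\le C\eta+F(\one)-V.
\]

\emph{Conclusion.} Only finitely many $\tau$ are corners of the path or isolated zeros of one of the functions $r_i-r_j$ and $r_i/\lambda_i-r_j/\lambda_j$. Remove neighbourhoods of these points, of the endpoints and of $\tau=1$, of total length at most $\eta$. The rest can be cut into finitely many good steps, to which we apply (\ref{step}). The removed pieces involve $O(\eta N)$ digits in all, and we allow every value for these. Taking $\eta$, $\eps'$ and $\delta$ small, in this order, proves the first bound with $\eps/2$ in place of $\eps$.

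For the second bound, cut $w$ at the positions $\lfloor N/\lambda_i\rfloor$ and apply Lemma \ref{typical} to each piece. This shows that each $w|_\one$ comes from at most $e^{nh([d])-NF(\one)+\eps N/2}$ typical words.
\end{proof}

\section{A stationary process}\label{process}

Fix a scheme, and let $\mathbb G$ be the closure of $\RR\ell$ in $\TT^\cK$. The next lemma replaces a sequence of large fibres by a process in which the phase is random and nearly independent of the digits.

\begin{lemma}\label{limit}
Suppose that $M^{(n)}\to M$, that $\theta^{(n)}$ is bounded, that $\delta_n\to0$ and $t_n\to\infty$, and that
\[
t_n^{-1}\log\mathcal N_{t_n}(M^{(n)},\theta^{(n)},\delta_n)\to\gamma'\ge0.
\]
Then there are jointly distributed random sequences $(\omega_K)_{K\in\cK}$ and a random $\theta\in[0,1)^\cK$ with the following properties, where $X_t$ is the initial configuration of length $t$ of $(\omega_K)$.
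\begin{itemize}
\item[(P1)] Each $\omega_K$ has law $\nu_K$.
\item[(P2)] Modulo $1$, the phase $\theta$ is uniformly distributed on a coset of $\mathbb G$.
\item[(P3)] $I(X_t;\theta)=o(t)$.
\item[(P4)] $H(X_t\mid Y(X_t;M,\theta),\theta)\ge\gamma't-O(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X$ be uniform on a largest set of $\delta_n$-typical configurations of length $t_n$ with a common output for $(M^{(n)},\theta^{(n)})$. Extend its words to infinite sequences in a fixed way. For $\tau\in[\sqrt{t_n},t_n-\sqrt{t_n}]$, delete the first $\lfloor\theta^{(n)}_K+\ell_K\tau\rfloor$ letters of the $K$-th sequence. Call the deleted part $Z(\tau)$ and the remaining part $\omega(\tau)$, and put $\theta(\tau)=\{\theta^{(n)}+\tau\ell\}$.

Let $\PP_n$ be the law of $(\omega(\tau),\theta(\tau))$ when $\tau$ is uniform and independent of $X$. Pass to a subsequence along which $\theta^{(n)}$ converges and $\PP_n$ converges weakly to some $\PP$. Typicality gives (P1), and equidistribution of linear flows gives (P2). In particular each $\theta_K$ is uniform on $[0,1)$. Hence, for each $q>0$, the map
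\[
\Psi_q(\omega,\theta)=\big((\omega_K\text{ shifted by }\lfloor\theta_K+\ell_Kq\rfloor)_K,\ \{\theta+q\ell\}\big)
\]
is continuous $\PP$-almost everywhere. It acts on the pairs above by $\tau\mapsto\tau+q$, so it preserves $\PP$.

\emph{Proof of (P3).} Fix $q$, and choose a partition $\mathcal P$ of $[0,1)^\cK$ into equal cubes such that $H(X_q\mid\mathcal P(\theta))\le H(X_q\mid\theta)+1$. Let $j=\lceil t/q\rceil$. The configurations $X_q\circ\Psi_{iq}$, $0\le i<j$, leave $e^{O(j)}$ possibilities for $X_t$, with a constant independent of $q$. The itinerary $(\mathcal P(\{\theta+iq\ell\}))_{i<j}$ takes a number of values that is polynomial in $j$. By invariance,
\[
H(X_t)\le j\big(H(X_q\mid\theta)+O(1)\big)+O_q(\log j).
\]
Therefore $\limsup_tH(X_t)/t\le\liminf_qH(X_q\mid\theta)/q$. As $H(X_q\mid\theta)\le H(X_q)$, both ratios converge to the same limit, and (P3) follows.

\emph{Proof of (P4).} Fix $q$, and let $\theta^*$ be the corner of the cube containing $\theta$ in a dyadic grid of mesh less than $e^{-\beta_1q}$. Let $X_q(\tau)$ be the initial configuration of length $q$ of $\omega(\tau)$, and put $Y(\tau)=Y(X_q(\tau);M,\theta(\tau)^*)$.

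The output of $X$ is constant. The computation in (\ref{magnify}) therefore shows that, for large $n$, $Z(\tau)$ determines $Y(\tau)$, with a bound independent of $q$, $n$ and $\tau$. Also, $Z(\tau)$ and $X_q(\tau)$ determine $Z(\tau+q)$. Thus, for each fixed $\tau$,
\[
H(Z(\tau+q)\mid Z(\tau))\le H(X_q(\tau)\mid Y(\tau))+O(1).
\]
Sum this along an arithmetic progression of step $q$, and average over its starting point. Since $H(X)=\gamma't_n+o(t_n)$, the mean of $H(X_q(\tau)\mid Y(\tau))$ over $\tau$ is at least $\gamma'q-O(1)$ for large $n$. Conditioning on $\mathcal P(\theta)$ instead of $\tau$ can only increase entropy, so
\[
H\big(X_q\mid Y(X_q;M,\theta^*),\mathcal P(\theta)\big)\ge\gamma'q-O(1)
\]
under $\PP_n$, for every finer dyadic partition $\mathcal P$. This inequality involves only the law of the finite-valued variable $(X_q,\mathcal P(\theta))$, so it passes to $\PP$. Now refine $\mathcal P$ indefinitely, and replace $\theta^*$ by $\theta$ at a cost of $O(1)$.
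\end{proof}

As a first consequence, upper bounds for $\gamma$ are uniform, and so they apply to randomly chosen maps.

\begin{corollary}\label{uniform}
Let $\mathcal M$ be a compact set of block maps of the same size on which $\gamma\le v$. For each $t$, let $X$ be a random configuration of length $t$, and suppose that for every $\delta$ it is $\delta$-typical with probability tending to $1$. Let $W$ be any random variable and $E$ any event, both depending on $t$. Let $M'$ and $\theta'$ be functions of $W$, with values in $\mathcal M$ and in a fixed bounded set respectively. If $s/t\in[0,1)$ is constant, then
\[
\PP(E)\,H\big(X\mid X_s,Y(X;M',\theta'),W;E\big)\le\PP(E)\,v(t-s)+o(t).
\]
\end{corollary}

\begin{proof}
We first claim that, given $\eps>0$ and a bounded set of phases, $\mathcal N_t(M,\theta,\delta)\le e^{(v+\eps)t}$ for small $\delta$ and large $t$, uniformly over $M\in\mathcal M$ and these phases. Otherwise Lemma \ref{limit} applies with some $M\in\mathcal M$ and some $\gamma'>v$. But (P1), the ergodic theorem and the definition of $\gamma(M)$ bound the left side of (P4) by $vt+o(t)$, a contradiction.

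By (\ref{magnify}), the conditioning variables determine $Y(X_{s,t};M',\theta'+\{s\ell\})$. By Lemma \ref{typical}(b), $X_{s,t}$ is $\delta$-typical outside an event of probability $o(1)$. Outside that event the claim leaves $O(e^{(v+\eps)(t-s)})$ possibilities for $X$, and on it there are $e^{O(t)}$. The estimate follows.
\end{proof}

\section{Proof of the main result}\label{proof}

We prove Theorem \ref{local} for a fixed scheme, by induction on the number of rows $\sum_ck_c$. If there are no rows, the output consists of the labels, and Lemma \ref{typical}(a) gives $\gamma(M)\le g(J)\le\Gamma(M)$.

Assume now that the theorem holds for block maps with fewer rows than $M$, and suppose for a contradiction that
\[
\gamma:=\gamma(M)>\Gamma:=\Gamma(M).
\]
Fix the process given by Lemma \ref{limit} with $\gamma'=\gamma$. The argument has three parts.
\begin{enumerate}
\item We choose a direction in which to vary the phase, and enlarge the output by adding its derivatives in this direction.
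\item We show that adding one more derivative does not decrease the entropy of the fibres. This uses the induction hypothesis.
\item Finitely many derivatives determine all the digits on which the output depends. This will contradict $\gamma>\Gamma$.
\end{enumerate}

\subsection{Differentiating the output}

If $i\ne j$ lie in the same class $C_c$, then $\ell_{K(i)}/\ell_{K(j)}=\lambda_j/\lambda_i$ is irrational. So $\mathbb G$ projects onto the $2$-torus of the coordinates $K(i)$ and $K(j)$, and the functional $\alpha\mapsto\lambda_i\alpha_{K(i)}-\lambda_j\alpha_{K(j)}$ is nonzero on the Lie algebra of $\mathbb G$. We can therefore fix a unit vector $\alpha$ in this Lie algebra such that the numbers
\[
a_i=\lambda_i\alpha_{K(i)}
\]
are distinct within each class. This is the only use of multiplicative independence. With $D=\operatorname{diag}(a_i)$ we have $\Delta_{\theta+u\alpha}=\Delta_\theta e^{uD}$.

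Write $\theta=\theta_0+u\alpha$ with $\theta_0\perp\alpha$. By (P2), conditionally on $\theta_0$, the variable $u$ is uniform on an interval of positive and bounded length. By bounded convergence,
\begin{equation}\label{uentropy}
H([u]_r\mid\theta_0)=r+o(r).
\end{equation}

Call $i\in C_c$ \emph{visible} if its column in $M_c$ is nonzero. Let $M_{c,j}$ be the matrix obtained by stacking $M_c,M_cD,\dots,M_cD^j$. Define $O_t^{c,j}$ by modifying $Y(X_t;M,\theta)$ as follows:
\begin{itemize}
\item for $c'<c$, replace the entry of class $c'$ by all the digits in $X_t$ of the visible coordinates in $C_{c'}$;
\item replace the entry of class $c$ by $[M_{c,j}\Delta_\theta\,x(X_t)^c]_{\beta_ct}$.
\end{itemize}
Thus $O_t^{1,0}=Y(X_t;M,\theta)$, while $O_t^{c_0+1,0}$ consists of the labels and all visible digits. We call $O=O^{c,j}$ \emph{extremal} if
\[
H(X_t\mid O_t,\theta)\ge\gamma t-o(t).
\]

\begin{observation}\label{split}
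If $O$ is extremal and $s/t\in(0,1)$ is constant, then
\[
H(X_s\mid O_t,\theta)=\gamma s+o(t),\qquad H(X_t\mid X_s,O_t,\theta)=\gamma(t-s)+o(t).
\]
\end{observation}

\begin{proof}
The pair $(O_t,\theta)$ determines both $Y(X_s;M,\theta)$ and $Y(X_t;M,\theta)$, so Corollary \ref{uniform} gives the two upper bounds. The sum of the two left sides is $H(X_t\mid O_t,\theta)$, which forces equality in both.
\end{proof}

\subsection{The induction step}

\begin{lemma}\label{derivative}
If $c\le c_0$ and $O^{c,j}$ is extremal, then $O^{c,j+1}$ is extremal.
\end{lemma}

\begin{proof}
We may assume $k_c\ge1$. Write $O=O^{c,j}$ and $\beta=\beta_c$. Choose $\eta\in(0,1/2)$ such that $(1-\eta)\beta\ge\beta_{c'}$ for all $c'>c$. Then choose $\kappa\in(0,1/2)$ with
\begin{equation}\label{kappa}
\kappa\beta<\eta(\gamma-\Gamma).
\end{equation}
Put $s=(1-\eta)t$ and $\sigma=\kappa t$. Let $\bar u$ be the left endpoint of $[u]_{\beta s}$, and put
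\[
\bar\theta=\theta_0+\bar u\alpha,\qquad\hat u=[u]_{\beta t}.
\]
Let $X'_t$ be a conditionally independent copy of $X_t$ given $(O_t,\theta)$, and let $X'_s$ and $X'_\sigma$ be its initial configurations. Define
\[
Q=(X_s,X'_s,\bar\theta),\qquad\zeta=M_{c,j}D\Delta_{\bar\theta}\big(x(X_s)-x(X'_s)\big)^c,\qquad E=\{|\zeta|\ge e^{-\beta\sigma}\}.
\]
Both $\zeta$ and $E$ depend only on $Q$.

The configurations $X_t$ and $X'_t$ have the same value of $O_t$. In particular they have the same labels. Put $\xi=x(X_t)-x(X'_t)$. Then
\begin{align}
M_{c'}\Delta_{\bar\theta}\,\xi^{c'}&=O(e^{-\beta_{c'}t})\qquad(c'\ne c),\label{other}\\
M_{c,j}\Delta_{\bar\theta}\,\xi^c+(u-\bar u)\zeta&=O(e^{-\beta t}).\label{taylor}
\end{align}
Indeed, for $c'<c$ the left side of (\ref{other}) vanishes. For $c'>c$ we use $|\theta-\bar\theta|\le e^{-\beta s}\le e^{-\beta_{c'}t}$. To get (\ref{taylor}), expand $\Delta_\theta=\Delta_{\bar\theta}e^{(u-\bar u)D}$ to first order in the relation $M_{c,j}\Delta_\theta\xi^c=O(e^{-\beta t})$. In the linear term replace $\xi^c$ by $(x(X_s)-x(X'_s))^c$. Both errors are $O(e^{-2\beta s})$, and $2s\ge t$.

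We claim that $\PP(E)\to0$. Suppose instead that $\PP(E)$ is bounded below along a sequence of values of $t$. In the first three steps we work along this sequence.

\smallskip
\emph{Step 1: $X_t$ and $Q$ say little about the fine digits of $u$.}
By (\ref{other}) and (\ref{taylor}), the pair $(X_s,\bar\theta)$ determines $Y(X'_s;M,\bar\theta)$. So Corollary \ref{uniform} gives $H(X'_s\mid X_s,\bar\theta)\le\gamma s+o(t)$. On the other hand, conditional independence and Observation \ref{split} give
\[
H(X'_s\mid X_t,\theta)=H(X_s\mid O_t,\theta)=\gamma s+o(t).
\]
Hence $I(X'_s;X_t,\theta\mid X_s,\bar\theta)=o(t)$, and in particular $I(\hat u;X'_s\mid X_t,\bar\theta)=o(t)$. By (P3) we also have $I(\hat u;X_t\mid\bar\theta)\le I(\theta;X_t)=o(t)$. Together with (\ref{uentropy}), these yield
\[
H(\hat u\mid X_t,Q)=H(\hat u\mid\bar\theta)-o(t)\ge\beta(t-s)-o(t).
\]
Given $\bar\theta$, the variable $\hat u$ takes $O(e^{\beta(t-s)})$ values. The lower bound therefore survives conditioning on $E$:
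\begin{equation}\label{fresh}
H(\hat u\mid X_t,Q;E)\ge\beta(t-s)-o(t).
\end{equation}

\emph{Step 2: on $E$, the entropy of $X'_t$ is large.}
By conditional independence and Observation \ref{split},
\[
H(X'_t\mid X_t,Q,\theta)=H(X'_t\mid X'_s,O_t,\theta)=\gamma(t-s)+o(t).
\]
By Corollary \ref{uniform}, the complement of $E$ contributes at most $(1-\PP(E))\gamma(t-s)+o(t)$ to this entropy. Thus
\[
H(X'_t\mid X_t,Q,\hat u;E)\ge H(X'_t\mid X_t,Q,\theta;E)\ge\gamma(t-s)-o(t).
\]
On $E$, equation (\ref{taylor}) shows that $(X_t,X'_t,Q)$ locates $u$ to within $O(e^{-\beta(t-\sigma)})$. So $H(\hat u\mid X_t,X'_t,Q;E)\le\beta\sigma+O(1)$. Combining these two bounds with (\ref{fresh}), we get
\begin{equation}\label{lower}
\begin{split}
H(X'_t\mid X_t,Q;E)&=H(X'_t\mid X_t,Q,\hat u;E)+I(X'_t;\hat u\mid X_t,Q;E)\\
&\ge(\gamma+\beta)(t-s)-\beta\sigma-o(t).
\end{split}
\end{equation}

\emph{Step 3: $X'_t$ lies in a fibre of a map with fewer rows.}
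Let $\zeta_0\in\RR^{k_c}$ consist of the first $k_c$ entries of $\zeta$. As a measurable function of $Q$, choose a $(k_c-1)\times k_c$ matrix $P$ with orthonormal rows and $P\zeta_0=0$. Let $M'$ be $M$ with $M_c$ replaced by $PM_c$. Then $M'$ ranges over a compact set of block maps with fewer rows than $M$. Multiplication by $P$ lowers ranks by at most one, so the induction hypothesis gives
\[
\gamma(M')\le\Gamma(M')\le\Gamma+\beta.
\]
Applying $P$ to the first $k_c$ rows of (\ref{taylor}) gives $PM_c\Delta_{\bar\theta}\,\xi^c=O(e^{-\beta t})$. Together with (\ref{other}), this shows that $(X_t,Q)$ determines $Y(X'_t;M',\bar\theta)$. By Corollary \ref{uniform},
\[
H(X'_t\mid X_t,Q;E)\le(\Gamma+\beta)(t-s)+o(t).
\]
Comparing with (\ref{lower}), we obtain $\eta(\gamma-\Gamma)\le\kappa\beta$, contrary to (\ref{kappa}). This proves that $\PP(E)\to0$.

\smallskip
\emph{Step 4: adding the derivative.}
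Let $Z=[M_{c,j}D\Delta_\theta\,x(X_\sigma)^c]_{\beta\sigma}$. Outside $E$ we have
\[
M_{c,j}D\Delta_\theta\big(x(X_\sigma)-x(X'_\sigma)\big)^c=\zeta+O(e^{-\beta\sigma})=O(e^{-\beta\sigma}).
\]
So, outside $E$, the pair $(X'_t,\theta)$ determines $Z$. By conditional independence,
\[
H(Z\mid O_t,\theta)=H(Z\mid X'_t,\theta)\le O(1)+\PP(E)\,O(t)=o(t).
\]
The triple $(O_t,\theta,Z)$ determines $O^{c,j+1}_\sigma$. Using Observation \ref{split} once more,
\[
H(X_\sigma\mid O^{c,j+1}_\sigma,\theta)\ge H(X_\sigma\mid O_t,\theta)-o(t)=\gamma\sigma-o(\sigma).
\]
As $\sigma=\kappa t$ takes all large values, $O^{c,j+1}$ is extremal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By (P4), $O^{1,0}$ is extremal. If $O^{c,0}$ is extremal, then so is $O^{c,d}$, by Lemma \ref{derivative}.

The $a_i$ are distinct on $C_c$. So the projection onto any one coordinate of $\RR^{C_c}$ is a polynomial in $D$ of degree less than $d$. It follows that $(O_t^{c,d},\theta)$ locates $x(X_t)_i$ to within $O(e^{-\beta_ct})$, for every visible $i\in C_c$. The possible values of $x(X_t)_i$ are $e^{-\beta_ct}$-separated, so $(O_t^{c,d},\theta)$ determines $O_t^{c+1,0}$. Hence $O^{c+1,0}$ is extremal.

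We conclude that $O^{c_0+1,0}$ is extremal. This output contains all of $X_t$ except the digits of the set $S_0$ of invisible coordinates. By (P1) and Lemma \ref{typical}(a), $\gamma\le g(S_0)$. The columns indexed by $S_0$ vanish, so $g(S_0)\le\Gamma$. This contradicts $\gamma>\Gamma$ and completes the induction.
\end{proof}

\subsection{Proof of the projection results}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fibres}]
\emph{Lower bound.} Let $\mu$ be ergodic and $V=V(\mu,L)$. By the ergodic theorem, the Shannon--McMillan--Breiman theorem and Egorov's theorem, there are sets $G$ of measure arbitrarily close to $1$ on which
\[
\emp(\omega_1\dots\omega_n)\to\mu,\qquad-\tfrac1n\log\mu([\omega_1\dots\omega_n])\to h([d])
\]
uniformly. With $n$ as in Theorem \ref{global}, we have $|x(\omega)-x(\omega_1\dots\omega_n)|=O(e^{-N})$. The second bound of that theorem therefore gives
\[
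\mu\{\omega\in G:|Lx(\omega)-y|\le e^{-N}\}\le e^{-N(V-2\eps)}
\]
for large $N$, uniformly in $y$. This is the second assertion of Theorem \ref{fibres}. By the mass distribution principle, $L\mu$ gives no mass to Borel sets of Hausdorff dimension less than $V$.

Now let $\mu$ be any invariant measure, with ergodic components $\mu_\omega$. Let $A_v$ be the set where the lower local dimension of $L\mu$ is less than $v$. By (D1), $L\mu_\omega(A_v)=0$ whenever $V(\mu_\omega,L)>v$. Integrating, and letting $v$ run over the rationals, we find that the lower local dimension of $L\mu$ at $Lx(\omega)$ is at least $V(\mu_\omega,L)$ for $\mu$-a.e.\ $\omega$.

\emph{Upper bound.} The image under $L$ of a box with sides $O(e^{-Nr_i})$, where $r\in[0,1]^d$, is covered by
\begin{equation}\label{cover}
O\big(e^{N(R(\one)-R(r))}\big)
\end{equation}
balls of radius $e^{-N}$. To see this, order the columns $v_i$ by increasing $r_i$ and orthonormalize them, discarding those that depend on earlier ones. In the direction produced by $v_i$ the image has length $O(e^{-Nr_i})$. The sum of $1-r_i$ over the retained columns is $R(\one)-R(r)$.

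Fix $v$, and let $\nu$ be invariant with $V(\nu,L)<v$. By (\ref{dualeq}) there are $r$ and $\eps>0$ with $F_\nu(r)+R(\one)-R(r)+\eps<v$. Cut sequences at the positions $\lfloor Nr_i/\lambda_i\rfloor$. Let $\Omega_{N_0}$ be the set of sequences whose nonempty finite pieces are all $\delta$-typical for $\nu$, for every $N\ge N_0$. Apply Lemma \ref{typical}(a) to the marginals of $\nu$, with $\pi$ constant. For small $\delta$ and large $N$, it shows that $\Omega_{N_0}$ has at most $e^{N(F_\nu(r)+\eps)}$ truncations $\omega|_r$. By (\ref{cover}), $Lx(\Omega_{N_0})$ has upper box dimension less than $v$.

A sequence that is generic for a measure at distance less than $\delta$ from $\nu$ lies in some $\Omega_{N_0}$. Countably many such neighbourhoods cover $\{\nu:V(\nu,L)<v\}$, and $\mu$-a.e.\ $\omega$ is generic for $\mu_\omega$. By (D2), the upper local dimension of $L\mu$ at $Lx(\omega)$ is at most $v$ for a.e.\ $\omega$ with $V(\mu_\omega,L)<v$. This proves Theorem \ref{main}.

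\emph{Fibres.} Let $\mu$ be ergodic. Taking $L=\mathrm{Id}$ gives $\dim\mu=F(\one)$. Given $\eps$, take $\delta$ from Theorem \ref{global}. The set $\Gen(\mu)$ is covered by countably many sets, on each of which all sufficiently long prefixes are $\delta$-typical. By the first bound of Theorem \ref{global}, each of these meets $L^{-1}(y)$ in a set of upper box dimension at most $F(\one)-V+\eps$. This completes the proof of Theorem \ref{fibres}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
Apply Theorem \ref{main} to $L$ and to the identity. By Lemma \ref{dual}, for $\mu$-a.e.\ $x$ the local dimension of $L\mu$ at $Lx$ is the minimum of $k$ and the local dimension of $\mu$ at $x$. Taking essential infima gives the statement for measures.

By a theorem of Kenyon and Peres \cite{KP}, every nonempty closed $T$-invariant set $A$ carries an ergodic measure of dimension $\dim_HA$. This gives the lower bound for $\dim_HL(A)$. The upper bound holds because $L$ is Lipschitz.
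\end{proof}

\section{Concluding remarks}\label{concl}

For self-affine sponges, Theorem \ref{main} also gives the Hausdorff dimension of the images under maps that are not in general position. The upper bound below adapts the covering argument of \cite{KP}.

\begin{corollary}
Let $\emptyset\ne\mathcal D\subseteq\Sigma$ and $A=x(\mathcal D^\NN)$. For every linear map $L$,
\[
\dim_HL(A)=\max_pV(p^\NN,L),
\]
where $p$ runs over the probability vectors on $\mathcal D$.
\end{corollary}

\begin{proof}
The lower bound follows from Theorem \ref{main}. For the Bernoulli measure $p^\NN$ we have $h(S)=H(p_S)$, where $p_S$ is the marginal of $p$ on $S$. So $\Phi(r)$ is concave in $p$ and convex in $r$. By (\ref{dualeq}) and the minimax theorem, there is $r\in[0,1]^d$ with
\[
\max_pV(p^\NN,L)=f+R(\one)-R(r),\qquad\text{where }f=\max_pF_{p^\NN}(r).
\]
Let $0=\tau_0<\tau_1<\cdots$ list $0$ and the numbers $r_i/\lambda_i$, and put $S_j=\{i:r_i/\lambda_i\ge\tau_j\}$. For $\omega\in\mathcal D^\NN$, let $p^{j,N}$ be the letter frequencies of $\omega$ in the positions $(\tau_{j-1}N,\tau_jN]$.

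Average $p^{j,N}$ over $N\le N'$ with weights proportional to $1/N$. Exchanging the sums shows that the result differs by $o(1)$ from the average of $\delta_{\omega_i}$ over $i\le N'$ with weights proportional to $1/i$, which does not depend on $j$. By concavity of entropy, for every $\eps>0$,
\[
\sum_j(\tau_j-\tau_{j-1})H\big((p^{j,N})_{S_j}\big)\le f+\eps
\]
for infinitely many $N$. Counting words with given letter frequencies, at most $e^{N(f+2\eps)}$ truncations $\omega|_r$ satisfy this inequality when $N$ is large. Now (\ref{cover}) gives $\dim_HL(A)\le f+R(\one)-R(r)+2\eps$.
\end{proof}

The arithmetic hypothesis in Theorem \ref{main} is necessary. Suppose that $m_1^a=m_2^b=m$, where we may assume $m\ge4$. Let $\nu$ be the law of a number whose base $m$ digits are independent and uniform in $\{0,1\}$. Put $\mu_0=\nu\times\nu\times\delta_0\times\dots\times\delta_0$, and let $\mu$ be the average of $T^j\mu_0$ over $0\le j<ab$. Then $\mu$ is ergodic, and for $Lx=x_1+x_2$ we have $V(\mu,L)=2\log2/\log m$. However, $L\mu_0=\nu*\nu$ has dimension $\frac32\log2/\log m$, so $\dim_*L\mu<V(\mu,L)$.

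We close with three things that are not proved here. We do not show that a general ergodic measure generates a CP-chain, as Gibbs measures do \cite{Alm}; our argument avoids that question. Theorem \ref{fibres} concerns the points that are generic for one measure, and it does not give the bound $\max\{0,\dim_HA-1\}$ for slices of a whole Bedford--McMullen carpet $A$; see \cite{Alg,AW} for results on that problem. Finally, when $A$ is an arbitrary closed invariant set and $L$ is not in general position, we obtain only the lower bound $\dim_HL(A)\ge\sup V(\mu,L)$, the supremum being over the ergodic measures on $A$.

\end{document}
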